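# The exact range of formality of Euclidean configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for all $k$ and $n$, whether the space of $k$ ordered points in $\mathbb R^n$ is formal over a field of positive characteristic, and whether it is formal over $\mathbb Z$. This settles a problem left open by Salvatore. The main tool is a vanishing theorem for the relative Quillen cohomology of the maps that forget points.

## 1. Introduction

A space $X$ is *formal over* a ring $\Lambda$ if $C^*(X;\Lambda)$ and $H^*(X;\Lambda)$ are connected by quasi-isomorphisms of associative dg algebras. The ordered configuration spaces $\mathrm{Conf}_k(\mathbb R^n)$ are formal in characteristic zero, by Arnold for $n=2$ and by Kontsevich and Lambrechts–Volić in general [LV]. Salvatore [S] asked what happens over $\mathbb Z$ and over $\mathbb F_p$. The best previous results I know are these.

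* $\mathrm{Conf}_k(\mathbb R^n)$ is formal over $\mathbb Z$ for $k\le n$, and for $(k,n)=(3,2)$ [S].
* $\mathrm{Conf}_k(\mathbb R^2)$ is not formal over $\mathbb F_2$ for $k\ge4$ [S].
* For $n\ge3$, formality over $\mathbb F_p$ holds through degree $(n-1)(p-2)$, and hence holds outright for $k\le p-1$. This is due to Boavida de Brito and Horel [BH, §13], improving on Cirici and Horel [CH, §8].

To my knowledge, no case of non-formality was known for $n\ge3$ or for odd $p$. The planar case at odd primes is recorded as open in [CH, Example 8.15]. We give the complete answer.

**Theorem A.** *Let $n\ge2$, and let $F$ be a field of characteristic $p>0$. Then $\mathrm{Conf}_k(\mathbb R^n)$ is formal over $F$ if and only if*
$$
k\le\begin{cases} n&\text{when $p=2$ and $n$ is odd},\\ (p-1)(n-2)+3&\text{otherwise.}\end{cases}
$$
*It is formal over $\mathbb Z$ if and only if $k\le 2\lfloor n/2\rfloor+1$.*

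For example, $\mathrm{Conf}_4(\mathbb R^2)$ is not formal in any positive characteristic. The simply connected space $\mathrm{Conf}_4(\mathbb R^3)$ is not formal over $\mathbb Z$.

**Method.** Hoang [H] relates the cotangent and Hochschild complexes of the little discs operad by treating the fibres $\bigvee_kS^{n-1}$ of $E_n(k+1)\to E_n(k)$ as a coefficient system. These fibres also appear in our study of cochain algebras.

The Quillen cohomology of the cochains on $k+1$ points, relative to the cochains on $k$ points, is a relative Hochschild cohomology. At the graded level its coefficients are built from the loop homology of those same fibres. We prove that it vanishes in a range (Theorem B in §3).

It follows that a homotopy derivation on $k$ points extends uniquely, to a certain order, to $k+p$ points. By uniqueness the extension is equivariant for permutations of the $p$ new points. Formality supplies derivations for which this contradicts the freeness of the permutation action (§4).

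The positive half (§5) combines Galois weights, as in [CH, BH], with the Koszul degree count of [S]. The last value of $k$ needs further arguments, which use the action of unitary groups.

## 2. Two Koszul dual algebras

Fix $n\ge2$ and a field $F$. Put $d=n-1$ and $\varepsilon=(-1)^n$. For a finite set $S$ write
$$X_S=\mathrm{Conf}_S(\mathbb R^n),\qquad C_S=C^*(X_S;F),\qquad A(S)=H^*(X_S;F).$$
The facts in this section are standard; see [CG], [P] and [S, §2].

The algebra $A(S)$ is generated by classes $\omega_{ab}=\varepsilon\omega_{ba}$ of degree $d$, subject to
$$\omega_{ab}^2=0,\qquad \omega_{ab}\omega_{bc}+\omega_{bc}\omega_{ca}+\omega_{ca}\omega_{ab}=0.$$
We call $A_j=H^{jd}$ the part of *weight* $j$. For any order on $S$, a basis is
$$\omega_{a_1b_1}\cdots\omega_{a_jb_j},\qquad a_i<b_i,\quad b_1<\dots<b_j. \tag{2.1}$$
This is a PBW basis, so $A(S)$ is Koszul.

The quadratic dual $N(S)$ has generators $t_{ab}=\varepsilon t_{ba}$ of weight one. Its relations, for distinct indices, are
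$$[t_{ab},t_{a'b'}]=0,\qquad [t_{ab},t_{ca}+t_{cb}]=0 .$$
Here $[u,v]=uv-\varepsilon^{|u||v|}vu$, and $|u|$ is the weight of $u$. With this sign rule, $N(S)$ is a cocommutative Hopf algebra with primitive generators. It acts on itself by the adjoint action $t\cdot u=[t,u]$.

Fix $z\in S$ and put $x_c=t_{zc}$. The $x_c$ generate a free associative algebra $T_z$, and multiplication $T_z\otimes N(S-z)\to N(S)$ is bijective. For distinct $a,b,c\ne z$ we have
$$[t_{ab},x_c]=0,\qquad [t_{ab},x_a]=-[x_b,x_a]. \tag{2.2}$$
Thus $T_z$ is a normal Hopf subalgebra with quotient $N(S-z)$. For $n\ge3$ it is the loop homology of the fibre of $X_S\to X_{S-z}$. Write $T_z^+$ for its augmentation ideal.

All modules will be weight graded, bounded below, and finite-dimensional in each weight. For an $N(S)$-module $M$, put
$$H^j(S;M)=\mathrm{Ext}^j_{N(S)}(F,M).$$
These groups are computed by the Koszul complex $A_\bullet(S)\otimes M$, with differential
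$$\delta(\alpha\otimes u)=\sum_{a<b}\omega_{ab}\alpha\otimes t_{ab}u. \tag{2.3}$$

Let $S\subset K$. Consider a Hochschild cochain $A(S)^{\otimes i}\to A(K)$ that lowers weight by $s$. Its restriction to $N_i(S)^*\subset A_1(S)^{\otimes i}$ is an element of
$$A_j(K)\otimes N_i(S),\qquad j=i-s. \tag{2.4}$$
By Koszulness, this restriction is a quasi-isomorphism from the Hochschild complex to $A_\bullet(K)\otimes N(S)$. The differential on the target is (2.3), up to the sign $(-\varepsilon)^s$, where $N(K)$ acts by the adjoint action through the quotient $N(K)\to N(S)$. Restricting cochains from $A(K)$ to $A(S)$ corresponds to applying this quotient map to the coefficients.

## 3. Rigidity of the forgetful maps

**Theorem B.** *Let $S\subset K$, and let $I$ be the kernel of $N(K)\to N(S)$, with the adjoint action. Over any field,*
$$H^j(K;I)=0\qquad\text{for }j\le |S|-2 .$$

The case $j=1$ is analogous to Ihara's injectivity theorem for derivations of braid Lie algebras [I].

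Write $\operatorname{depth}_SM\ge h$ if $H^j(S;M)=0$ for all $j<h$.

**Lemma 3.1.**

(a) *If $M$ has a filtration, finite in each weight, whose layers have depth $\ge h$, then $M$ has depth $\ge h$.*

(b) *If $M$ has depth $\ge h$, then so does $M\otimes M'\cong M'\otimes M$, for every $M'$.*

(c) *Let $v\in S$, and let $L$ be an $N(S-v)$-module of depth $\ge h$, inflated to $N(S)$. Then $\operatorname{depth}_SL\ge h$, and inflation $H^h(S-v;L)\to H^h(S;L)$ is bijective.*

(d) *With $L$ as in (c), suppose that some $t_{vc}$ acts injectively on the $N(S)$-module $M$. Then $\operatorname{depth}_S(M\otimes L)\ge h+1$.*

*Proof.* The complex (2.3) is the direct sum over $s$ of the finite complexes $\bigoplus_jA_j\otimes M_{j+s}$. This gives (a). For (b), filter $M'$ by weight and apply (a).

For (c) and (d), use the Cartan–Eilenberg spectral sequence
$$H^a\big(S-v;\ \mathrm{Ext}^b_{T_v}(F,M)\otimes L\big)\Longrightarrow H^{a+b}(S;M\otimes L).$$
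By (b), its terms with $a<h$ vanish. Taking $M=F$ gives (c). In (d), the row $b=0$ vanishes as well. ∎

Fix distinct $z,w\in S$. Put $R=S-\{z,w\}$ and $\kappa=x_w=t_{zw}$. Let $J\subset T_z$ be the two-sided ideal generated by $\kappa$. It is an $N(S)$-submodule, by (2.2). Let $T(R)\subset T_z$ be the free algebra on the $x_c$ with $c\in R$.

Every word in $J$ is uniquely of the form $u\kappa y$ with $u\in T(R)$. Call $y$ its *tail*. By (2.2), no generator of $N(S)$ shortens the tail. Modulo words with a longer tail, the generators change only $u$, and they act as follows, for $a,b,c\in R$:
$$t_{zc}\cdot u=x_cu,\qquad t_{wc}\cdot u=-\varepsilon^{|u|}ux_c,\qquad t_{zw}\cdot u=0,\qquad t_{ab}\cdot u=[t_{ab},u]. \tag{3.1}$$
For the second formula, note that $[t_{wc},\kappa]=-x_c\kappa+\varepsilon\kappa x_c$. The action of $t_{wc}$ on a letter of $u$ creates an earlier $\kappa$, and so lengthens the tail.

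Let $P_R$ denote $T(R)$ with the action (3.1). It is the quotient of $J$ by the words with nonempty tail. Every layer of the filtration of $J$ by tail length is a sum of shifted copies of $P_R$.

**Lemma 3.2.** *The modules $P_R$ and $J$ have depth $\ge |S|-2$.*

*Proof.* By Lemma 3.1(a), it suffices to treat $P_R$. We induct on $|R|$. There is nothing to prove if $R$ is empty. Otherwise choose $v\in R$.

Give $T(R)$ the coproduct for which the $x_c$ are primitive. Each operator in (3.1) is a coderivation. Hence the coproduct $P_R\to P_R\otimes P_R$ is a module map, and so is the counit. Setting $x_v=0$ gives a module map from $P_R$ to the inflation of $P_{R-v}$. We obtain module maps
$$P_R\longrightarrow P_R\otimes P_{R-v}\xrightarrow{\ 1\otimes\text{counit}\ }P_R$$
whose composite is the identity.

The element $t_{zv}$ acts injectively on $P_R$. By induction and Lemma 3.1(d), the middle module has depth $\ge|R|$. So does its retract $P_R$. ∎

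**Lemma 3.3.** *The module $T_z^+$ has depth $\ge|S|-2$.*

*Proof.* We induct on $h=|S|-2$. There is nothing to prove for $h\le0$. For $h\ge1$, choose $w$ as above and put $S'=S-w$.

The quotient $L=T_z^+/J=T(R)^+$ is inflated from $S'$, where it has depth $\ge h-1$ by induction. Lemmas 3.1(c) and 3.2 show that $T_z^+$ has depth $\ge h-1$, and that
$$H^{h-1}(S;T_z^+)\longrightarrow H^{h-1}(S;L)$$
is injective. We show that this map is zero.

Consider the doubling homomorphism
$$N(S')\to N(S),\qquad t_{ab}\mapsto t_{ab},\quad t_{zc}\mapsto t_{zc}+t_{wc}\qquad(a,b,c\in R).$$
It is a section of the quotient map. By Lemma 3.1(c), restriction along it is an isomorphism $H^{h-1}(S;L)\to H^{h-1}(S';L)$. From now on $N(S')$ acts through doubling.

Let $\xi\in H^{h-1}(S';T_z^+)$ be a class restricted from $S$. It suffices to show that $\xi$ maps to zero in $H^{h-1}(S';L)$.

The image of doubling commutes with $\kappa$ in the graded sense. So $\xi$ is restricted from $N(S')\otimes F[\kappa]$, and is therefore annihilated by $\kappa$. The operator $[\kappa,-]$ factors as $T_z^+\to J\subset T_z^+$. The map
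$$H^{h-1}(S';J)\to H^{h-1}(S';T_z^+)$$
is injective, because $H^{h-2}(S';L)=0$. Hence $[\kappa,\xi]=0$ already in $H^{h-1}(S';J)$.

By (3.1), the restriction of $P_R$ along doubling is the adjoint module $T(R)=F\oplus L$. The composite
$$T_z^+\xrightarrow{[\kappa,-]}J\longrightarrow P_R\longrightarrow L$$
kills $J$ and sends $u\in T(R)^+$ to $-\varepsilon^{|u|}u$. Up to this sign it is the quotient map. So $\xi$ maps to zero in $H^{h-1}(S';L)$. ∎

*Proof of Theorem B.* First suppose $K=S\sqcup\{z\}$, so that $I=T_z^+N(S)$. Let $L_i\subset N(S)$ be the span of products of at most $i$ primitive elements. It is stable under the adjoint action of $N(S)$. Since $T_z$ is normal, $[x_c,L_i]\subset T_zL_{i-1}$.

The subspaces $T_z^+L_i$ therefore filter $I$ by submodules. The layers are the tensor product modules $T_z^+\otimes(L_i/L_{i-1})$. By Lemmas 3.3 and 3.1, $I$ has depth $\ge|K|-2=|S|-1$.

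In general, add the points of $K-S$ one at a time. This filters $I$ by inflations of kernels of the type just treated, each of depth $\ge|S|-1$. Apply Lemma 3.1(a) and (c). ∎

## 4. Non-formality

### 4.1 Extending derivations

For a map of dg algebras $C\to C'$, let
$$D(C,C')=\prod_{i\ge1}\mathrm{Hom}(C^{\otimes i},C')[1-i],$$
with the Hochschild differential. This is the complex of derived derivations, which computes Quillen cohomology. Up to a shift, it differs from the Hochschild complex only by the term $C'$ in arity zero. That term cancels in the relative complexes used below.

Filter $D$ by applying the canonical truncation to each factor:
$$D^{\ge s}(C,C')=\prod_{i\ge1}\big(\tau_{\le-sd}\,\mathrm{Hom}(C^{\otimes i},C')\big)[1-i].$$
Put $D^{[s_0,s_1]}=D^{\ge s_0}/D^{\ge s_1+1}$. These constructions preserve quasi-isomorphisms in each variable.

For $S\subset K$, the cohomology of $\mathrm{Hom}(C_S^{\otimes i},C_K)$ lies in degrees divisible by $d$. So $D^{[s,s]}(C_S,C_K)$ maps by a natural quasi-isomorphism to the part of $D(A(S),A(K))$ that lowers weight by $s$. There, a cochain of arity $i=j+s$ has total degree
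$$i-1-sd=j-1-s(n-2). \tag{4.1}$$

For a finite group $G$, write $M^{hG}=\mathrm{RHom}_{F[G]}(F,M)$.

**Proposition 4.1.** *Let $K=S\sqcup Q$, and let $G$ be a group of permutations of $Q$. Let $\partial$ be a $G$-invariant derivation of $A(K)$ of degree $-s_0d$ that preserves $A(S)$. Suppose that $C_S$ is formal, that $s_1\ge s_0$, and that*
$$|S|\ge 4+s_1(n-2)-s_0d .$$
*Then the class of $\partial$ lifts from $D^{[s_0,s_0]}(C_K,C_K)^{hG}$ to $D^{[s_0,s_1]}(C_K,C_K)^{hG}$.*

*Proof.* Consider the homotopy fibre of the restriction map
$$D^{[s,s]}(C_K,C_K)\to D^{[s,s]}(C_S,C_K).$$
By (2.4), its cohomology in degree (4.1) is a summand of $H^j(K;I)$. By Theorem B, this cohomology vanishes in degrees $\le|S|-3-s(n-2)$. For $s\le s_1$, that includes all degrees $\le1-s_0d$.

This vanishing range is preserved by extensions and by $(-)^{hG}$. Hence restriction gives an isomorphism
$$H^{-s_0d}\big(D^{[s_0,s_1]}(C_K,C_K)^{hG}\big)\xrightarrow{\ \cong\ }H^{-s_0d}\big(D^{[s_0,s_1]}(C_S,C_K)^{hG}\big). \tag{4.2}$$
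The same holds with $s_0$ in place of $s_1$.

Since $C_S$ is formal, every derivation of $A(S)$ of degree $-s_0d$ lifts to a class in $D^{[s_0,s_1]}(C_S,C_S)$. Lift $\partial|_{A(S)}$, and push the lift forward along $C_S\to C_K$. This map has $G$-invariant image, so we get a class on the right of (4.2).

Take its preimage under (4.2). The leading term of this preimage has the same restriction as $\partial$. By (4.2) for $s_1=s_0$, it equals the class of $\partial$. ∎

### 4.2 The Euler derivation

**Proposition 4.2.** *If $\operatorname{char}F=p$ and $|S|\ge(p-1)(n-2)+4$, then $C_S$ is not formal.*

*Proof.* Suppose it is formal. Let $G=\mathbb Z/p$ permute a set $Q$ of $p$ points cyclically. Apply Proposition 4.1, with $s_0=0$ and $s_1=p-1$, to the derivation that multiplies $A_j(K)$ by $j$.

Put $M_j=\tau_{\le jd}C_K$ and $M=M_{p-1}$. Take the arity one component of the lift and restrict it to $M$. The complex $\mathrm{Hom}(M,C_K)$ has no cohomology in degrees $\le-pd$. So this component defines a morphism $M\to C_K$ in the derived category of $F[G]$-modules. It factors through a morphism $E\colon M\to M$, which acts on $H^{jd}$ as multiplication by $j$.

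The restriction of $E-j$ to $M_j$ is zero on top cohomology, so it factors through $M_{j-1}$. Composing these factorizations gives
$$M=M_{p-1}\to M_{p-2}\to\dots\to M_0=F.$$
On $H^0$ this composite is multiplication by $\pm(p-1)!$, which is nonzero in $F$. Hence the unit $F\to M$ splits in the derived category of $F[G]$-modules.

The complex $C_Q$ has cohomology only in degrees $\le(p-1)d$. So $C_Q\to C_K$ factors through $M$, and the unit $F\to C_Q$ splits too. Thus $H^*(G;F)\to H^*_G(X_Q;F)$ is injective.

But $G$ acts freely on the finite-dimensional manifold $X_Q$, so the target vanishes in high degrees. The source does not, a contradiction. ∎

### 4.3 Characteristic two in odd dimensions

**Proposition 4.3.** *If $\operatorname{char}F=2$, $n$ is odd and $|S|\ge n+1$, then $C_S$ is not formal.*

*Proof.* Suppose it is formal. Let $G=\mathbb Z/2$ exchange the two points of a set $Q$. Then $X_Q$ is equivariantly equivalent to $S^d$ with the antipodal action.

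In characteristic two, setting $\partial\omega_{ab}=1$ for all pairs respects the relations of $A(K)$. It defines an invariant derivation of degree $-d$. Apply Proposition 4.1 with $s_0=1$ and $s_1=2$. Its numerical hypothesis is exactly $|S|\ge n+1$.

Restrict the lift to $C_Q$ and keep the components of arity one and two. For $i\le2$, the complex $\mathrm{Hom}(C_Q^{\otimes i},C_K)$ has no cohomology in degrees $\le-3d$. So we obtain a morphism $C_Q\to C_K[-d]$ in the derived category of $F[G]$-modules. It induces $\partial$, and the arity two component shows that it satisfies the Leibniz rule in that category.

Tensor with $C^*(S^d)$, using the antipodal action, and take equivariant cohomology. We get a derivation
$$\tilde\partial\colon H^*_G(S^d\times S^d)\longrightarrow H^{*-d}_G(S^d\times X_K)$$
that is linear over $H^*(G;F)=F[\theta]$.

Let $U\in H^d_G(S^d\times S^d)$ be Poincaré dual to the diagonal $\mathbb RP^d\subset(S^d\times S^d)/G$. The normal bundle of the diagonal is $T\mathbb RP^d$. Its top Stiefel–Whitney class is $(d+1)\theta^d=\theta^d$, since $d$ is even. Therefore $U^2=\theta^dU$.

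Non-equivariantly, $U$ is $\omega\otimes1+1\otimes\omega$. Hence $\tilde\partial U=1$ in $H^0_G$, and
$$\theta^d=\tilde\partial(\theta^dU)=\tilde\partial(U^2)=2U=0\quad\text{in }H^d_G(S^d\times X_K).$$
But $S^d\times X_K$ is connected and has no cohomology in degrees $1,\dots,d-1$. The Serre spectral sequence then shows that $\theta^d\ne0$, a contradiction. ∎

## 5. Formality

Write $X=\mathrm{Conf}_k(\mathbb R^n)$ with $k\ge2$, and write $A$ and $N$ for the corresponding algebras. For a prime $p$, put
$$r=(p-1)(n-2)+2.$$

Let $Z$ be the fibre of $X\to\mathrm{Conf}_2(\mathbb R^n)$. Its cohomology is $A/(\omega_{12})$. The monomials (2.1) that do not involve $\omega_{12}$ form a PBW basis of it. So $H^*(Z)$ is Koszul with top weight $k-2$, while $A$ has top weight $k-1$. The same holds over $\mathbb Z$.

### 5.1 Obstructions

We recall Kadeishvili's obstruction theory [K]. Let $C$ be a dg algebra over $\mathbb Z$ or a field. Suppose its cohomology $B$ is free of finite rank, Koszul, and generated in degree $d$.

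In a minimal $A_\infty$-model, only the operations $m_{sd+2}$ can be nonzero, and $m_{sd+2}$ lowers weight by $s$. Call the model *$\nu$-sparse* if $m_{sd+2}=0$ unless $\nu$ divides $s$. Every model is $1$-sparse.

The first nonzero higher operation $m_{sd+2}$ is a Hochschild cocycle. As in (2.4), its class is represented in
$$B_j\otimes B^!_{j+s},\qquad j=s(n-2)+2. \tag{5.1}$$
If the class vanishes, an $A_\infty$-isotopy with a single higher component, of arity $sd+1$, removes the operation. This isotopy preserves $\nu$-sparseness. The arities increase at each step, so the process converges. This proves the following.

**Lemma 5.1.** *If $C$ has a $\nu$-sparse model and $B_j=0$ for $j\ge\nu(n-2)+2$, then $C$ is formal.*

### 5.2 Weights

We use Galois weights, following [CH, BH]. Since we also need an equivariant version, we give a construction.

Write $\mathbb R^n=V_0\times V_1\times\dots\times V_\ell$, where $V_0$ is a real vector space and $V_i=\mathbb C^q$ for $i\ge1$. The group $\mathbf G=GL_q(\mathbb C)^\ell$ acts on $X$.

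For a graph $\Gamma$ on $\{1,\dots,k\}$, let $U_\Gamma(V)\subset V^k$ consist of the tuples in which adjacent vertices have distinct entries. Then $X$ is covered by the invariant open sets $\prod_iU_{\Gamma_i}(V_i)$, where $\Gamma_0\cup\dots\cup\Gamma_\ell$ is the complete graph. This cover is closed under intersections. So, with $\mathbb F_p$-coefficients, there is an equivalence of $E_\infty$-algebras
$$C^*(X_{h\mathbf G})\simeq\operatorname*{holim}_{(\Gamma_i)}\ C^*(U_{\Gamma_0}(V_0))\otimes\bigotimes_{i=1}^\ell C^*\big(U_{\Gamma_i}(\mathbb C^q)_{hGL_q}\big).$$

By Artin's comparison theorem, each factor with $i\ge1$ is the étale cochain algebra of a simplicial variety defined over $\mathbb Q$. It therefore carries a natural Galois action. Given a generator $\lambda$ of $\mathbb F_p^\times$, choose a Galois element acting by $\lambda$ on $H^2(\mathbb P^1;\mathbb F_p)$. Apply it to the last factor, and then permute the factors $1,\dots,\ell$ cyclically.

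This defines an automorphism $g$ of $C^*(X_{h\mathbf G})$. It is compatible with forgetting points, with the map from $C^*(B\mathbf G)$, and with restriction to the fixed locus $X^{\mathbf G}=\mathrm{Conf}_k(V_0)$.

Such an automorphism produces a grading. Complexes with an automorphism that is locally finite on cohomology form the derived $\infty$-category of locally finite $F[g^{\pm1}]$-modules. When the eigenvalues lie in $F$, decomposition into generalized eigenspaces is exact and symmetric monoidal; see [CH, §2]. Our diagrams of algebras therefore have $F^\times$-graded models, and we may take graded minimal models.

**Lemma 5.2.** *The algebras $C^*(X;\mathbb F_p)$ and $C^*(Z;\mathbb F_p)$ have $(p-1)$-sparse models.*

*Proof.* Use the construction above with $\ell=q=1$, omitting the homotopy orbits. It also applies to $Z$, if the first two points are fixed at $0,1\in V_1$.

For $k=2$, the class $\omega_{12}$ corresponds to the Thom class of the diagonal. This is the product of the Thom classes for $V_0$ and $V_1$, so $g\omega_{12}=\lambda\omega_{12}$. By naturality, $g$ acts on weight $j$ by $\lambda^j$, for both $X$ and $Z$. An operation that preserves eigenvalues must therefore lower weight by a multiple of $p-1$. ∎

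Lemmas 5.1 and 5.2 give the following. Its integral part is Salvatore's theorem.

**Corollary 5.3.** *The space $X$ is formal over $\mathbb Z$ for $k\le n$, and over $\mathbb F_p$ for $k\le r$.*

### 5.3 One more point in even dimensions

**Proposition 5.4.** *If $n=2m$, then $X$ is formal over $\mathbb Z$ for $k\le n+1$, and over $\mathbb F_p$ for $k\le r+1$.*

*Proof.* Let $Y=\Sigma(\mathbb CP^{m-1}_+)\to U(m)$ be the standard map given by complex reflections. Its composite with the orbit map $U(m)\to S^d$ has degree $\pm1$ on the top cell [SE, Ch. IV].

Since $Y$ is a suspension, its cochains have a model in which the augmentation ideal has zero product. Evaluation on the top cell is then a dg algebra map from this model to $H^*(S^d)$.

The action of $U(m)$ gives a map $Y\times Z\to X$. We obtain a morphism in the homotopy category of dg algebras:
$$C^*(X)\to C^*(Y)\otimes C^*(Z)\to H^*(S^d)\otimes C^*(Z).$$
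On cohomology it sends $\omega_{12}$ to a generator of $H^d(S^d)$. Modulo that generator, it is the surjection $H^*(X)\to H^*(Z)$. So it is surjective on cohomology. Both sides are free of rank $k!$, so it is a quasi-isomorphism.

Now apply Lemma 5.1 to $Z$, whose top weight is $k-2$. Take $\nu=1$ over $\mathbb Z$, and $\nu=p-1$ over $\mathbb F_p$. ∎

### 5.4 One more point when $n$ and $p$ are odd

Assume that $n$ and $p$ are odd. For a linear order $\sigma$ on $\{1,\dots,k\}$, let $\eta_{ab}(\sigma)$ be $1$ if $a$ precedes $b$, and $-1$ otherwise. Put
$$c_\sigma=\sum_{a<b}\eta_{ab}(\sigma)\,t_{ab}\in N .$$

**Lemma 5.5.** *The operator $[c_\sigma,-]$ is a differential on $N$ with no cohomology in positive weight.*

*Proof.* Let $z$ be the first point of $\sigma$, and rename the others $1,\dots,k-1$ in order. The elements $y_j=x_1+\dots+x_j$ freely generate $T_z$. We have $c_\sigma=y_{k-1}+c'$, where $c'$ is the corresponding element for the remaining points. By (2.2),
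$$[c',y_j]=-[y_j,\,y_{k-1}-y_j],\qquad\text{so}\qquad[c_\sigma,y_j]=2y_j^2 .$$
Thus $T_z$ is a free product of dg algebras $F[y]$ with differential $y\mapsto2y^2$. Each has acyclic augmentation ideal, and hence so does $T_z$.

The element $y_{k-1}$ commutes, in the graded sense, with the algebra $N'$ of the remaining points. So $N=T_z\otimes N'$ is a tensor product of complexes. The result follows by induction on $k$. ∎

**Proposition 5.6.** *If $n$ and $p$ are odd and $k=r+1$, then $X$ is formal over $\mathbb F_p$.*

*Proof.* We have $n\ge3$, and $A_j=0$ for $j>r$. By (5.1), a $(p-1)$-sparse model has just one obstruction. It is the class of $m_i$, where $i=(p-1)d+2$, and it is represented in $A_r\otimes N_i$. We first work over $F=\overline{\mathbb F}_p$.

Write $d=2q\ell$, where $q$ is a power of $p$ and $p\nmid\ell$. Choose $\zeta\in F^\times$ of order $\ell(p-1)$. Apply §5.2 with these $q$ and $\ell$, with $V_0=\mathbb R$, and with $\lambda=\zeta^\ell$.

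*Step 1: equivariant cohomology.* The ring $H=H^*(B\mathbf G)$ is polynomial on Chern classes $c_j^{(a)}$, for $1\le j\le q$ and $1\le a\le\ell$. The automorphism acts by
$$gc_j^{(a)}=c_j^{(a+1)}\quad(a<\ell),\qquad gc_j^{(\ell)}=\lambda^jc_j^{(1)}.$$
Put $e=\frac12\prod_ac_q^{(a)}$. Then $ge=\lambda^qe=\lambda e$.

All cohomology here is even, so $H^*_{\mathbf G}(X)$ is free over $H$ on lifts of the basis (2.1). The components of $X^{\mathbf G}=\mathrm{Conf}_k(\mathbb R)$ are contractible and are indexed by the orders $\sigma$.

For $k=2$, we have $X\simeq S^d$ with two fixed poles. The Thom class of one pole restricts to $2e$ there and to $0$ at the other pole. Subtracting $e$ and pulling back, we obtain lifts $\tilde\omega_{ab}$ of $\omega_{ab}$ that restrict to $e\eta_{ab}$ on $X^{\mathbf G}$, for a suitable choice of orientation.

The monomials (2.1), written in the $\eta_{ab}$, form a basis of the functions on the set of orders. This follows by induction on $k$: once the first $k-1$ points are ordered, the functions $1,\eta_{1k},\dots,\eta_{k-1,k}$ form a basis of the functions on the $k$ positions of the last point. So restriction to $X^{\mathbf G}$ is injective on equivariant cohomology. It follows that
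$$g\tilde\omega_{ab}=\lambda\tilde\omega_{ab},\qquad \tilde\omega_{ab}^2=e^2,\qquad \tilde\omega_{ab}\tilde\omega_{bc}+\tilde\omega_{bc}\tilde\omega_{ca}+\tilde\omega_{ca}\tilde\omega_{ab}=-e^2. \tag{5.2}$$

Let $\mathcal V_j$ be the space of functions on orders that are polynomials of degree $\le j$ in the $\eta_{ab}$. Then $\mathcal V_j/\mathcal V_{j-1}=A_j$, and $\mathcal V_r=\mathcal V_{k-1}$ contains every function. This is the Varchenko–Gelfand filtration; for its relation to equivariant cohomology, see [M].

*Step 2: a one-parameter family.* The automorphism $g$ of $H$ has order prime to $p$. So $H$ is a polynomial ring on eigenvectors.

A polynomial algebra on one generator of even degree has an $E_2$-cell structure with only even cells. This is [ABM, Proposition 3.11] for degree zero, and the other degrees follow by even shearing, which is symmetric monoidal over $F$. The cohomology of $C^*(B\mathbf G)$ is even, so there is no obstruction to extending a map over these cells. Hence each polynomial generator of $H$ is realized by an augmented, $F^\times$-graded $E_2$-map from a polynomial algebra to $C^*(B\mathbf G)$.

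Multiplying these maps, using the $E_\infty$-structure of the target, gives an equivalence $H\to C^*(B\mathbf G)$ of augmented graded $E_2$-algebras. We may therefore regard $C^*(X_{h\mathbf G})$ as an $F^\times$-graded dg algebra over $H$.

Let $\hbar$ have degree $2q$ and eigenvalue $\zeta$. Define $H\to F[\hbar]$ by $c_q^{(a)}\mapsto\zeta^a\hbar$, sending the other Chern classes to zero. This map is $g$-equivariant, and it sends $e$ to a nonzero multiple of $\hbar^\ell$. Put
$$\tilde C=F[\hbar]\otimes^{\mathbb L}_HC^*(X_{h\mathbf G}).$$
Its cohomology is free over $F[\hbar]$ on the monomials (2.1) in the $\tilde\omega_{ab}$. By the Eilenberg–Moore theorem, its derived reduction modulo $\hbar$ is $C^*(X)$.

Choose a minimal model of $\tilde C$ that is $F[\hbar]$-linear, graded and strictly unital. Suppose an operation, applied to monomials of total weight $j'$, produces $\hbar^b$ times a monomial of weight $j$. Comparing eigenvalues gives
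$$b+\ell j\equiv\ell j'\pmod{\ell(p-1)}.$$
So $\ell$ divides $b$, and $s=j'-j-b/\ell$ is divisible by $p-1$. Comparing degrees shows that the operation has arity $sd+2$.

Thus the first possible higher operation is $m_i$, and it is a normalized Hochschild cocycle. Reduction modulo $\hbar$ gives a $(p-1)$-sparse model of $C^*(X)$.

*Step 3: the obstruction vanishes.* Identify $A_1$ with the span of the $\tilde\omega_{ab}$, and evaluate $m_i$ on $N_i^*\subset A_1^{\otimes i}$. The values are homogeneous of degree $r$ in $e$ and the $\tilde\omega_{ab}$. Substituting $\tilde\omega_{ab}=e\eta_{ab}$ and dividing by $e^r$ gives an element $f\in\mathcal V_r\otimes N_i$. Its image in $A_r\otimes N_i$ represents the obstruction.

Evaluate the cocycle equation on $N_{i+1}^*$. By (5.2), each quadratic relation of $A$ multiplies to a scalar in $F[\hbar]$. Since $m_i$ is normalized, the inner terms of the equation vanish. The two outer terms say that
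$$[c_\sigma,f(\sigma)]=0\qquad\text{for every order }\sigma .$$
By Lemma 5.5, there is a function $u$ with values in $N_{i-1}$ such that $f(\sigma)=[c_\sigma,u(\sigma)]$.

Reversal of orders negates $c_\sigma$, and acts on $\mathcal V_j/\mathcal V_{j-1}$ by $(-1)^j$. Replace $f$ by its component of reversal eigenvalue $(-1)^r$, and $u$ by its component of eigenvalue $(-1)^{r-1}$. This changes neither the equation nor the image of $f$ in $A_r\otimes N_i$.

Now $u$ lies in $\mathcal V_r\otimes N_{i-1}$, as every function does. Its eigenvalue forces it into $\mathcal V_{r-1}\otimes N_{i-1}$. Passing to leading terms shows that the obstruction is the coboundary (2.3) of the image of $u$ in $A_{r-1}\otimes N_{i-1}$. So $X$ is formal over $\overline{\mathbb F}_p$.

*Step 4: descent.* Take the sparse model $(A,m)$ over $\mathbb F_p$ given by Lemma 5.2. By Step 3 it becomes isotopic to $(A,m_2)$ over $\overline{\mathbb F}_p$. Transport the Euler derivation $E$ along this isotopy. We get a coderivation $E+f_2+f_3+\cdots$ of the bar construction that commutes with $m$.

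Since $m_3,\dots,m_{i-1}$ vanish, the arity $i$ part of this condition is
$$[m_i,E]+[m_2,f_{i-1}]=0.$$
Also $[m_i,E]=\pm(p-1)m_i$. So $m_i$ is a Hochschild coboundary over $\overline{\mathbb F}_p$. This is a linear condition, so it holds over $\mathbb F_p$. As $m_i$ is the only obstruction, $X$ is formal over $\mathbb F_p$. ∎

## 6. Proof of Theorem A

The case $k\le1$ is trivial. Propositions 4.2 and 4.3 give non-formality above the stated bound, over every field of characteristic $p$. Corollary 5.3 and Propositions 5.4 and 5.6 give formality over $\mathbb F_p$ up to that bound, and hence over every extension of $\mathbb F_p$.

Over $\mathbb Z$, Corollary 5.3 and Proposition 5.4 give formality for $k\le2\lfloor n/2\rfloor+1$. Conversely, the integral cohomology is free, so formality over $\mathbb Z$ implies formality over $\mathbb F_2$. The bound for $p=2$ is exactly $2\lfloor n/2\rfloor+1$. ∎
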